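\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\hcf}{hcf}

\begin{document}

\title{Unramified cohomology of degree four for moduli spaces of
representations of quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic $0$ containing a primitive $n$th
root of unity. We determine all cohomological invariants of degree four
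of central simple algebras of degree $n$. Modulo constants and
multiples of the Brauer class there is exactly one when $4$ divides
$n$, and there is none otherwise. It follows that tuples of $n$ by $n$
matrices up to simultaneous conjugacy have trivial unramified
cohomology in degree four for every $n$. So does the moduli space
attached to any Schur root of any quiver.
\end{abstract}

\section{Introduction}

Notation, and the precise form of the general results that we quote,
are collected in section \ref{terms}.

Let $\alpha$ be a Schur root of a quiver and let
$n=\hcf_v(\alpha(v))$. Schofield \cite{Sch} proved that a moduli space
of representations of dimension vector $\alpha$ is birational to a
variety of tuples of $n$ by $n$ matrices up to simultaneous conjugacy.
This leaves one question, which is Procesi's: how close are these
varieties to being rational? They are rational for $n\leq4$ by work of
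Procesi and Formanek, and for $n=5$ by a recent theorem of Belmans
\cite{Bel}, whose introduction gives the history. They are stably
rational when $n$ divides $420$ \cite{BL}, and retract rational when $n$
is square-free or twice a square-free number. Over the complex numbers
no published result decides stable rationality for any other $n$.

The classical obstructions to stable and retract rationality are the
unramified cohomology groups. Saltman showed that for every $n$ they
are trivial in degree two \cite{Sal85} and in degree three
\cite{Sal97}. The first of these results was carried over to quivers in
\cite{LS} and has been proved again geometrically in \cite{BPT}; the
second also follows from Merkurjev's determination of the cohomological
invariants of degree three of $PGL_n$ \cite{Mer}. In degree four
something new happens. Rost, Serre and Tignol \cite{RST} found in the
trace form of an algebra of degree $4$ an invariant that is not a
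multiple of the Brauer class, and Baek and Merkurjev \cite{BM}
determined the invariants with coefficients modulo $2$ for algebras of
that degree.

We settle degree four for all $n$. Over a field $k$ of characteristic
$0$ containing the $n$th roots of unity, the group of normalised
invariants of $PGL_n$ with values in $H^4(-,\Q/\Z(3))$ is
\[
K_2(k)/n\ \oplus\ \Z/2\quad\text{if }4\mid n,\qquad\qquad
K_2(k)/n\quad\text{otherwise},
\]
and none of its non-zero elements is unramified (theorems \ref{class}
and \ref{unram}). Thus the unramified cohomology of degree four of
every moduli space attached to a Schur root is trivial, and it stays
trivial over every extension of the ground field (theorem
\ref{quiver}). The main difficulty is at the prime $2$ when $8$ divides
$n$.

There are three steps. In section \ref{cycles} we bound the number of
invariants by the torsion in the third graded piece of the filtration
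by codimension on the representation ring of $PGL_n$. The relation
between degree four cohomology and cycles of codimension three is known
\cite{Kahn,Voi}, as is the filtration \cite{Tot,KM}, and this step is
modelled on the treatment of degree three in \cite{Mer}.

The work lies in computing the filtration. In section \ref{ring} we
study the linear forms modulo $p$ that kill its fourth step. Pushing
line bundles forward from powers of the Severi--Brauer variety turns
such a form into an invariant of an infinitesimal additive group, and
the cohomology of that group leaves very few possibilities. When $8$
divides $n$ there is still one possibility too many. Section
\ref{elliptic} removes it by computing an elliptic genus of the
Severi--Brauer variety in characteristic $2$ and comparing the answer
with the degree formula of Levine and Morel. The results are assembled
in section \ref{final}.

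We should say plainly that this does not answer Procesi's question for
any new value of $n$. It shows that a proof of irrationality by
unramified cohomology would have to take place in degree at least five.
Our method does not reach that far, since the group that would replace
$\CH^3$ is no longer controlled by the representation ring. Is the
unramified cohomology trivial in every degree?

\section{Terminology}
\label{terms}

Throughout, $n\geq2$ and $k$ is a field of characteristic $0$ containing
a fixed primitive $n$th root of unity. We write $G=PGL_n$, and
$(s,t)_n$ for the symbol algebra of degree $n$. For a field $K$ over
$k$ put $H^i(K)=H^i(K,\Q/\Z(i-1))$. A class in $H^i(K)$ is
\emph{unramified} if its residue vanishes at every discrete valuation
of $K$ that is trivial on $k$. For $K$ finitely generated these classes
form a group $H^i_{nr}(K/k)$, which is unchanged by purely
transcendental extension of $K$. We call it \emph{trivial} if it equals
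$H^i(k)$.

An \emph{invariant} of degree $i$ assigns to each central simple algebra
$A$ of degree $n$ over an extension $K$ of $k$ an element of $H^i(K)$,
compatibly with extension of $K$. It is \emph{normalised} if it
vanishes on $M_n(k)$. The normalised invariants form a group
$\Inv^i(n)$. Let $[A]\in H^2(K,\mu_n)$ be the Brauer class. The
invariants $A\mapsto x\cup[A]$ with
$x\in H^{i-2}(k,\mu_n^{\otimes(i-2)})=K_{i-2}(k)/n$ are called
\emph{decomposable}; we use these for $i=3,4$. Every element of
$\Inv^3(n)$ is decomposable \cite{Mer}.

Let $U\subset M_n^m$ be the open set of tuples that generate $M_n$, where
$m$ is so large that the complement of $U$ has codimension greater than
$n+10$. Then $Y=U/G$ is a smooth quasi-projective variety and $U\to Y$
is a torsor. So $Y$ carries an Azumaya algebra $\cA$, and every algebra
of degree $n$ over $K$ is the fibre of $\cA$ at a $K$-point. Evaluation
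at the generic point identifies the group of all invariants of degree
$i$ with $H^0(Y,\cH^i)$, where $\cH^i$ is the Zariski sheaf associated
to $H^i_{\et}(-,\Q/\Z(i-1))$ \cite[Part I, Appendix C]{GMS}.

In the degrees that concern us $Y$ has the cohomology of $BG$. For
$i=0,\dots,5$ the groups $H^i(BPGL_n(\mathbb{C}),\Z)$ are
\begin{equation}\label{top}
\Z,\quad0,\quad0,\quad\Z/n,\quad\Z,\quad0 .
\end{equation}
Here $H^3$ is generated by the Bockstein of the Brauer class. The class
$c=c_2(\cA)$ is a generator of $H^4$ for even $n$ and twice a generator
for odd $n$ \cite{AW,Gu1}.

By the Beilinson--Lichtenbaum theorem \cite{Voe}, for smooth $X$ we have
$H^i(X,\Z(j))=H^i_{\et}(X,\Z(j))$ when $i\leq j+1$, and there is an
exact sequence
\begin{multline}\label{BLseq}
0\to H^{j+2}(X,\Z(j))\to H^{j+2}_{\et}(X,\Z(j))\to H^0(X,\cH^{j+1})\\
\to H^{j+3}(X,\Z(j))\to H^{j+3}_{\et}(X,\Z(j));
\end{multline}
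see \cite{Kahn}. Motivic and \'etale motivic cohomology agree
rationally. The rational motivic cohomology of $Y$ embeds in the Weyl
invariants of that of $U/T$, for $T$ a maximal torus, with equality for
Chow groups. Hence $\CH^2(Y)$ has rank $1$, $\CH^3(Y)$ has rank $1$ if
$n\geq3$, and
\begin{equation}\label{rat}
H^3(Y,\Q(2))=0,\qquad H^5(Y,\Q(3))=(k^*\otimes\Q)\,c .
\end{equation}

The representation ring $R$ of $G$ maps onto $K_0(Y)$. Let $F^d\subset R$
be the inverse image of the subgroup of classes supported in
codimension at least $d$. The filtration is multiplicative, $F^1$ is
the augmentation ideal, and duality acts on $F^d/F^{d+1}$ by $(-1)^d$.
There is a surjection $\CH^d(Y)\to F^d/F^{d+1}$ whose kernel is killed
by $(d-1)!$. In particular $F^1=F^2$, because $G$ has no characters.
For $d=3$ the Brown--Gersten--Quillen spectral sequence shows that the
kernel is a quotient of $H^1(Y,\mathcal{K}_2)=H^3(Y,\Z(2))$.

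Lastly, we use two theorems from \cite{LM}. Algebraic cobordism
$\Omega^*$ is the universal oriented cohomology theory on smooth
varieties, and its coefficient ring is the Lazard ring $\LL$. Moreover
$\Omega^*(Y)\otimes_{\LL}\Z=\CH^*(Y)$, so homogeneous elements of
$\Omega^*(Y)$ that generate the group $\CH^*(Y)$ generate $\Omega^*(Y)$
as an $\LL$-module. This is a form of the generalised degree formula,
and it remains true after localising at a prime.

\section{Invariants and cycles}
\label{cycles}

Call an invariant \emph{ramified} if one of its values has a non-zero
residue.

\begin{lemma}\label{test}
If the generic value of an invariant lies in $H^i_{nr}(k(Y)/k)$, then
the invariant is not ramified. If $i=3$ or $4$ and $x\neq0$, then the
decomposable invariant $x\cup[A]$ has a non-zero residue at the algebra
$(s,t)_n$ over $k(s,t)$.
\end{lemma}

\begin{proof}
An unramified class is a section of $\cH^i$ over a smooth
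compactification of $Y$. A $K$-point of $Y$ extends to a point of the
compactification over any discrete valuation ring of $K$ containing
$k$, and this gives the first statement. For the second, take residues
at $t=0$ and then at $s=0$. The result is $\pm x$, regarded by means of
the root of unity as an element of $H^1(k,\Z/n)$ or $H^2(k,\mu_n)$.
These groups embed in $H^1(k)$ and $H^2(k)$.
\end{proof}

\begin{lemma}\label{primary}
Let $n=p^rl$ with $l$ prime to $p$. Restriction along $B\mapsto M_l(B)$
identifies the $p$-primary part of $\Inv^i(n)$ with $\Inv^i(p^r)$.
\end{lemma}

\begin{proof}
An algebra of degree $n$ has a splitting field of degree dividing $n$,
so $n$ kills $\Inv^i(n)$. Write $A=A_p\otimes A'$ with $A_p$ of degree
$p^r$. An extension of degree prime to $p$ splits $A'$, so a
$p$-primary invariant takes the same value on $A$ and on $M_l(A_p)$.
Thus $A\mapsto A_p$ induces the inverse map.
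\end{proof}

\emph{From here to the end of section \ref{elliptic} we assume that
$n=p^r$, and all abelian groups are localised at $p$.}

\begin{lemma}\label{low}
\begin{enumerate}
\item The group $H^3(Y,\Z(2))$ is cyclic.
\item The group $\CH^2(Y)$ is free of rank one, generated by $c$.
\item The image of $H^5_{\et}(Y,\Z(3))$ in $H^0(Y,\cH^4)$ is generated by
the constant and the decomposable invariants.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{top}), the cohomology of $Y_{\bar k}$ with coefficients
$\Q/\Z(j)$ in degrees $0,\dots,4$ is
\[
\Q/\Z(j),\quad0,\quad\mu_n^{\otimes(j-1)}[\cA],\quad0,\quad
\Q/\Z(j-2)\,c .
\]
The classes $1$, $[\cA]$ and $c$ are defined over $k$. So the
Hochschild--Serre spectral sequence shows that for $i\leq4$ the group
$H^i_{\et}(Y,\Q/\Z(j))$ is generated by their products with classes
from $k$. Since no differential arrives at $E^{1,4}$, it also shows that
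multiplication by $c$ is an injection
\begin{equation}\label{inj}
k^*\otimes\Q/\Z=H^1(k,\Q/\Z(1))\longrightarrow H^5_{\et}(Y,\Q/\Z(3)).
\end{equation}

By (\ref{rat}), $H^3(Y,\Z(2))=H^3_{\et}(Y,\Z(2))$ is a quotient of
$H^2_{\et}(Y,\Q/\Z(2))$. The classes from $k$ map to zero because
$H^3(k,\Z(2))=0$. What remains is the cyclic group $\mu_n[\cA]$, which
proves the first part.

By (\ref{BLseq}), $\CH^2(Y)$ embeds in $H^4_{\et}(Y,\Z(2))$. A torsion
element therefore comes from a class $x_0+x\cup[\cA]$ in
$H^3_{\et}(Y,\Q/\Z(2))$, with $x_0$ and $x$ from $k$, which defines the
zero invariant. Evaluating at $M_n(k)$ gives $x_0=0$, and lemma
\ref{test} gives $x=0$. So $\CH^2(Y)$ is torsion-free of rank one, and
$c$ is not divisible by $p$ because its cohomology class is not.

Let $y\in H^5_{\et}(Y,\Z(3))$. By (\ref{rat}) there are $a\geq0$ and
$x\in k^*$ with $p^ay=x\,c$ up to torsion. Then $x\otimes p^{-a}$ is in
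the kernel of (\ref{inj}), so up to torsion $x$ is the $p^a$th power of
some $x'$. Hence $y-x'c$ is torsion and comes from
$H^4_{\et}(Y,\Q/\Z(3))$. Multiples of $c$ vanish at the generic point,
and the third part follows.
\end{proof}

\begin{theorem}\label{bound}
The index of the decomposable invariants in $\Inv^4(n)$ is at most the
order of the torsion subgroup of $F^3/F^4$.
\end{theorem}

\begin{proof}
By (\ref{BLseq}) and lemma \ref{low}, the index is the order of the
kernel $N$ of $\CH^3(Y)\to H^6_{\et}(Y,\Z(3))$, and $N$ is a torsion
group. The kernel of $\CH^3(Y)\to F^3/F^4$ is cyclic by lemma
\ref{low}, and it is killed by $2$. This finishes the proof for odd
$p$. For $p=2$ it is enough to exhibit a torsion class outside $N$. We
use the construction by motivic Steenrod operations found in
\cite{Gu2}.

The root of unity lets us regard $[\cA]$ as an element of
$H^2(Y,\Z/n(2))$. Let $w\in H^3(Y,\Z(2))$ be its integral Bockstein,
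and let $z\in\CH^3(Y)$ be the integral Bockstein of
$Sq^2w\in H^5(Y,\Z/2(3))$. Then $2z=0$. This class is defined over
$\Q(\mu_n)$, so we may compute its geometric cohomology class over
$\mathbb{C}$, using the topological operations. Restrict to the subgroup
$(\Z/n)^2$ of $G$ that gives rise to symbol algebras. Let $a_1,a_2$ be
its basic characters modulo $n$, and let $b_1,b_2$ be their integral
Bocksteins. Modulo $2$ the class $w$ restricts to $b_1a_2+a_1b_2$, and
so $Sq^2w$ restricts to $b_1^2a_2+a_1b_2^2$. Therefore $z$ restricts to
$\frac n2(b_1^2b_2+b_1b_2^2)$, which is non-zero in
$H^6((\Z/n)^2,\Z)$. Hence $z\notin N$.
\end{proof}

\section{Linear forms on the representation ring}
\label{ring}

Let $V$ be the standard representation of $SL_n$ and put
$y_j=(-1)^j\Lambda^{n-j}V$ for $0<j<n$. The representation ring of
$SL_n$ is the polynomial ring in the $y_j$, and $R$ is spanned by the
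monomials $y_{j_1}\cdots y_{j_s}$ with $j_1+\dots+j_s\equiv0\pmod n$. We
call $s$ the \emph{length} of the monomial. The dimension of each $y_j$
is divisible by $p$, so the augmentation ideal of $R/pR$ is spanned by
the monomials of positive length.

Let $\cD$ be the space of additive maps $\nu\colon R\to\F_p$ that vanish
on $1$ and on $F^4$. It is dual to $M/pM$, where $M=F^2/F^4$. We extend
each $\nu$ by zero on the monomials that are not in $R$. Since
$F^1F^1=F^2F^2\subset F^4$, the module $M$ is finitely generated, and
$\nu$ kills the product of any two non-constant monomials of $R$. Every
monomial of $R$ of length greater than $n$ is such a product. We may
therefore define the \emph{length} of a non-zero $\nu$ to be the greatest
length of a monomial on which it does not vanish; it lies between $2$
and $n$. Let $\cD_2\subset\cD$ consist of $0$ and the forms of length
$2$.

Put $\cO=\F_p[X]/(X^n-1)=\F_p[x]/(x^n)$, where $x=X-1$. We write $X_i$
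and $x_i$ for the variables in $\cO^{\otimes s}$, and $\fn$ for the ideal
$(x_1,\dots,x_s)$. To a form $\nu$ of length $s$ we attach the non-zero
element
\[
\Theta_\nu=\sum_{j_1,\dots,j_s=1}^{n-1}\nu(y_{j_1}\cdots y_{j_s})
\,(X_1^{j_1}-1)\cdots(X_s^{j_s}-1)\ \in\ \cO^{\otimes s}.
\]

\begin{lemma}\label{order}
If $\nu\in\cD$ has length $s$, then $\Theta_\nu\in\fn^{(s-1)n-2}$.
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_s$ denote the tautological line bundles on the factors
of $\PP(V)^{s+1}$. The $SL_n$-equivariant Grothendieck ring of this
variety is free over $\Z[y_1,\dots,y_{n-1}]$ on the monomials in the
$X_i$ with all exponents between $0$ and $n-1$. The Euler
characteristic $\chi$ takes the value $1$ on the monomial $1$ and the
value $0$ on the others. Modulo $p$ the defining relations read
\[
X_i^n=1+P(X_i),\qquad\text{where }P(X)=\sum_{j=1}^{n-1}y_jX^j .
\]

The line bundles $L_i=X_i/X_0$ are $G$-equivariant. So they descend to
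$(U\times\PP(V)^{s+1})/G$, which is projective over $Y$ of relative
dimension $(s+1)(n-1)$. A product of $d$ factors of the form $L_i-1$ is
supported in codimension $d$, and so its Euler characteristic lies in
$F^{d-(s+1)(n-1)}$. Therefore, for every monomial $g$ of degree at
least $n-s+3$ in the $L_i-1$, the form $\nu$ kills the Euler
characteristic of
\[
g\prod_{i=1}^s(L_i-1)^n\equiv
g\,X_0^{-sn}\prod_{i=1}^s\bigl(P(X_i)-P(X_0)\bigr)\pmod p .
\]

The last product is homogeneous of length $s$ in the $y_j$, and $\nu$
kills all longer monomials. So in evaluating $\nu\chi$ we may replace
each $X_i^n$ by $1$, apply $\nu$ to the coefficients, and take the
coefficient of $1$. Every surviving term has total degree divisible by
$n$ in the $X_i$, so we may also put $X_0=1$. Then $g$ becomes a
monomial in the $x_i$ and the product becomes $\Theta_\nu$.

We have shown that for every $g\in\fn^{n-s+3}$ the coefficient of the
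identity in $g\Theta_\nu$ is zero, where $\cO^{\otimes s}$ is viewed as
the group algebra of $(\Z/n)^s$. That coefficient defines a
non-degenerate pairing, so $\Theta_\nu$ annihilates $\fn^{n-s+3}$. The
annihilator of $\fn^d$ is $\fn^{s(n-1)-d+1}$, which gives the result.
\end{proof}

Let $\Gamma=\operatorname{Spec}\F_p[u]/(u^n)$ be the $r$th Frobenius
kernel of the additive group. It acts on $\cO$ by $x\mapsto x+u$, and
hence on $\bar\cO=\cO/\F_p$ and diagonally on its tensor powers. All of
these are graded by giving $x$ and $u$ degree $1$.

\begin{lemma}\label{frob}
For $d>sn/2$, the space of $\Gamma$-invariants of degree $d$ in
$\bar\cO^{\otimes s}$ is a quotient of the degree $d$ part of
$\bar\cO^{\otimes(s-1)}$.
\end{lemma}

\begin{proof}
For a graded $\Gamma$-module $W$, the module $\cO\otimes W$ is coinduced.
It has no higher cohomology, and its invariants are isomorphic to $W$
as a graded space. The sequences
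$0\to W\to\cO\otimes W\to\bar\cO\otimes W\to0$ therefore give an exact
sequence of graded spaces
\[
\bar\cO^{\otimes(s-1)}\to(\bar\cO^{\otimes s})^\Gamma\to
H^1(\Gamma,\bar\cO^{\otimes(s-1)})\cong H^s(\Gamma,\F_p).
\]
The algebra dual to $\F_p[u]/(u^n)$ is a tensor product of algebras
$\F_p[D_i]/(D_i^p)$ for $0\leq i<r$, where $D_i$ is dual to $u^{p^i}$. So
$H^*(\Gamma,\F_p)$ is generated by elements of $H^1$ of degree
$p^i\leq n/2$ and elements of $H^2$ of degree $p^{i+1}\leq n$. Thus
$H^s(\Gamma,\F_p)$ is zero in degrees above $sn/2$.
\end{proof}

\begin{lemma}\label{long}
The space $\cD/\cD_2$ has dimension at most one.
\end{lemma}

\begin{proof}
Let $\nu$ have length $s$. Identify $\bar\cO$ with $x\cO$, so that
$\Theta_\nu\in\bar\cO^{\otimes s}$. In this quotient it equals
$\sum\nu(y_{j_1}\cdots y_{j_s})X_1^{j_1}\cdots X_s^{j_s}$, which is
invariant under $X_i\mapsto(1+u)X_i$ because $(1+u)^n=1$. This
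substitution is $x_i\mapsto x_i+u+ux_i$. Comparing terms of lowest total
degree shows that the lowest homogeneous part of $\Theta_\nu$ is
$\Gamma$-invariant. By lemma \ref{order} its degree $d$ is at least
$(s-1)n-2$.

The top degree of $\bar\cO^{\otimes(s-1)}$ is $(s-1)(n-1)$, and in that
degree it has dimension one. If $s\geq4$ then $n\geq4$, so $d$ exceeds
both $sn/2$ and $(s-1)(n-1)$. This contradicts lemma \ref{frob}. Hence
$s\leq3$.

Suppose that $s=3$ and $n\geq5$. Then $d\geq2n-2>3n/2$. So $d=2n-2$, and
the lowest part of $\Theta_\nu$ lies on a line that does not depend on
$\nu$. Given two forms of length $3$, take a non-trivial linear
combination in which these lowest parts cancel. It cannot have length
$3$, so it lies in $\cD_2$.

If $n=3$ the only monomials of length $3$ in $R$ are $y_1^3$ and $y_2^3$,
and if $n=4$ they are $y_1^2y_2$ and $y_3^2y_2$. By lemma \ref{order}
the coefficient of $x_1x_2x_3$, respectively $x_1x_2x_3^2$, in
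$\Theta_\nu$ is zero. In each case this says that $\nu$ takes the same
value on the two monomials.
\end{proof}

When $p=2$ we put $q=n/2$, and we write $\nu_0\colon R\to\F_2$ for the
coefficient of $y_q^2$.

\begin{lemma}\label{short}
If $p$ is odd then $\dim\cD_2\leq1$. If $p=2$, $n\geq8$ and
$\nu_0\notin\cD$, then $\dim\cD_2\leq2$.
\end{lemma}

\begin{proof}
The monomials $y_jy_{n-j}$ are self-dual, so every $\nu\in\cD_2$ is
invariant under duality. If $p$ is odd, $\nu$ therefore kills
$F^3/F^4$, and $F^2/F^3$ is cyclic by lemma \ref{low}.

Let $p=2$ and $n\geq8$. A form $\nu\in\cD_2$ is determined by
\[
f=\sum_{j=1}^{n-1}\nu(y_jy_{n-j})(X^j-1)=\sum_{d=1}^{n-1}f_dx^d .
\]
Apply to $\Theta_\nu$ the automorphism $X_2\mapsto X_2^{-1}$, which
preserves $\fn$. Lemma \ref{order} becomes
\[
\delta f:=\sum_j\nu(y_jy_{n-j})(X_1^j-1)(X_2^j-1)
=f(x_1+x_2+x_1x_2)-f(x_1)-f(x_2)\in\fn^{n-2}.
\]
The coefficient of $x_1^dx_2^d$ in $\delta f$ is
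$\sum_j\nu(y_jy_{n-j})\binom jd^2=f_d$. So $f_d=0$ for $d<q-1$.

Now $\delta(x^q)=x_1^qx_2^q$ lies in $\fn^{n-2}$, and hence so does
$\delta(f-f_qx^q)$. If $f\neq f_qx^q$, let $x^d$ be the lowest term of
the difference. Then $q-1\leq d<n$ and $d\neq q$, so $d$ is not a power
of $2$. Hence $(x_1+x_2)^d-x_1^d-x_2^d\neq0$, which forces $d\geq n-2$.
Thus $\cD_2$ embeds in the span of $x^q$, $x^{n-2}$ and $x^{n-1}$. The
element $x^q$ corresponds to $\nu_0$, so by hypothesis it is not in the
image.
\end{proof}

\section{An elliptic genus}
\label{elliptic}

Lemma \ref{order} cannot exclude $\nu_0$. We shall prove that there is an
element of $F^4$ on which $\nu_0$ is non-zero without writing one down.

\begin{lemma}\label{genus}
If $n=2^r\geq8$, then $\nu_0$ does not vanish on $F^4$.
\end{lemma}

\begin{proof}
We first describe $\nu_0$ by restriction. Let
$\rho\colon\mathbb{G}_m\to G$ send $\xi$ to the diagonal matrix in which
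$1$ and $\xi$ each occur $q$ times. With $\eta^2=\xi$, a lift to $SL_n$
has eigenvalues $\eta^{\pm1}$, and its characteristic polynomial is
$X^n+(\eta^q+\eta^{-q})X^q+1$ modulo $2$. So modulo $2$ the $y_j$ with
$j\neq q$ restrict to zero, and $y_q^2$ restricts to
$\xi^{-q}(\xi-1)^n$. Therefore, for $a\in R$,
\begin{equation}\label{res}
\rho^*a=\dim a+\nu_0(a)(\xi-1)^n\quad\text{in }\F_2[\xi]/(\xi-1)^{n+1}.
\end{equation}
This map is reduction modulo $2$ of pull-back along a morphism
$Y'\to Y$. Indeed, take
$Y'=((\mathbb{A}^{n+1}\setminus0)\times U)/\mathbb{G}_m$. It is open in a
vector bundle over $\PP^n$ with complement of codimension greater than
$n$, so $K_0(Y')=K_0(\PP^n)$. In particular $\nu_0$ is defined on
$K_0(Y)$.

Next, consider the elliptic curve over $\F_2(t)$ whose Weierstrass
coefficients are $a_1=1$, $a_3=t$ and $a_2=a_4=a_6=0$. Let
$\Phi(z_1,z_2)=z_1+z_2+z_1z_2+\cdots$ be its formal group law in the
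usual coordinate \cite[IV.1]{Sil}. The coefficient of $z_1^iz_2^j$ is
homogeneous of weight $i+j-1$ in the Weierstrass coefficients. So the
classifying map of $\Phi$ sends an element of $\LL$ of dimension $d$ to
a polynomial in $t$ of degree at most $d/3$. The inverse for $\Phi$ is
$\iota(z)=z/(1+z+t\,w(z))$, where $w(z)=z^3+\cdots$, and so
\begin{equation}\label{inverse}
\frac1z+\frac1{\iota(z)}=1+tz^2+\cdots .
\end{equation}

Let $E$ be an algebraic closure of $\F_2(t)$. As $\Phi$ has height one,
there is an isomorphism $\sigma\in E[[x]]$ from the multiplicative law
to $\Phi$. Comparing quadratic terms gives $\sigma'(0)=\sigma'(0)^2$, so
$\sigma(x)=x+\cdots$. Give $K_0\otimes E$ the orientation
$c_1(L)=\sigma(1-L^{-1})$, and let $\Td$ be the multiplicative class with
\[
\Td(L)=\frac{1-L^{-1}}{\sigma(1-L^{-1})}.
\]
By universality there is a ring homomorphism
$\vartheta\colon\Omega^*\to K_0\otimes E$ that commutes with pull-back and
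with Chern classes. It classifies $\Phi$ on $\LL$, and it sends the
class of a projective morphism $h\colon Z\to Y$ to $h_*\Td(T_h)$, where
$T_h$ is the virtual tangent bundle. We extend $\nu_0$ linearly over $E$
and evaluate $\nu_0\vartheta[S]$ in two ways, where $S\to Y$ is the
Severi--Brauer variety of $\cA$.

Over $Y'$ the variety $S$ becomes the projective bundle of
$(1\oplus\xi)^{\oplus q}$. Let $X$ be its tautological line bundle. Then
the Todd class of its relative tangent bundle is $\tau^q$, where
$\tau=\Td(X^{-1})\Td(\xi X^{-1})$. By Weierstrass division in
$E[[\xi-1,X-1]]$ we may write
\[
\tau=b_0+b_1X+b_2(X-1)(X-\xi),\qquad b_0,b_1\in E[[\xi-1]].
\]
The $q$th power of $(X-1)(X-\xi)$ vanishes on the projective bundle, so
there $\tau^q=b_0^q+b_1^qX^q$. Since $0<q<n$, its direct image is
$b_0^q$. Put $z=\sigma(1-\xi^{-1})$. The values of $\tau$ at $X=1$ and
$X=\xi$ are $(1-\xi^{-1})/z$ and $(1-\xi)/\iota(z)$, from which
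$b_0=1/z+1/\iota(z)$. By (\ref{inverse}),
$b_0^q=1+t^q(\xi-1)^n+\cdots$. So (\ref{res}) gives
\begin{equation}\label{value}
\nu_0\vartheta[S]=t^q .
\end{equation}

On the other hand, $\CH^1(Y)=0$ and $\CH^2(Y)$ is generated by $c$. So in
$\Omega^*(Y)$, localised at $2$, we have
\[
[S]=\ell+\ell'c_2(\cA)+\sum_i\ell_i\,[Z_i\to Y].
\]
Here the coefficients lie in $\LL$, each $Z_i$ is smooth and projective
over $Y$ with $\dim Y-\dim Z_i=d_i\geq3$, and $\ell_i$ has dimension
$n-1+d_i$. The first term is killed by $\nu_0\vartheta$. So is the
second: over $Y'$ the bundle $\cA$ is a sum of $q^2$ copies of one
bundle, so in characteristic $2$ its Chern polynomial is a $q^2$th
power and its second Chern class is zero.

Suppose now that $\nu_0(F^4)=0$. Then the terms with $d_i\geq4$ are
killed too. If $d_i=3$, then modulo classes supported in codimension
four, $\vartheta[Z_i\to Y]$ is the direct image of the structure sheaf,
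and so $\nu_0\vartheta[Z_i\to Y]\in\F_2$. It follows that
$\nu_0\vartheta[S]$ is a polynomial in $t$ of degree at most $(n+2)/3$.
By (\ref{value}) we get $3q\leq2q+2$, which is false for $n\geq8$.
\end{proof}

\begin{theorem}\label{torsion}
The group $F^3/F^4$ is torsion-free if $p$ is odd or $n=2$. If
$n=2^r\geq4$, its torsion subgroup has order at most $2$.
\end{theorem}

\begin{proof}
Since $F^2/F^3$ is free, the torsion in question is that of
$M=F^2/F^4$. The minimal number of generators of $M$ is $\dim\cD$. If
$n=2$ this is at most $1$, and $M$ has rank $1$. Otherwise $M$ has rank
$2$. If $p$ is odd, then $\dim\cD\leq2$ by lemmas \ref{long} and
\ref{short}, so $M$ is free.

Let $n=2^r\geq4$. Then $\dim\cD_2\leq2$: for $n=4$ there are only two
monomials of length $2$, and for $n\geq8$ we use lemmas \ref{short} and
\ref{genus}. By lemma \ref{long}, either $M$ is free, or
$\dim\cD_2=2$, $\dim\cD=3$ and the torsion of $M$ is cyclic.

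In the second case let $M'\subset M$ be generated by the elements
$y_jy_{n-j}-\dim(y_jy_{n-j})$. No non-zero form in $\cD_2$ kills $M'$, so
$M/M'$ is cyclic. Duality fixes $M'$ pointwise, so $M'$ has rank at most
one. Hence $M/M'$ is free, and the torsion of $M$ lies in $M'$. The
torsion is thus fixed by duality. It also lies in $F^3/F^4$, where
duality acts by $-1$. So it is killed by $2$.
\end{proof}

\section{Matrices and moduli spaces}
\label{final}

It remains to see that the bound is attained. The following extension
of the invariant of \cite{RST} is routine. For a central simple algebra
$A$ over $K$ let $q_A(a)=\Trd(a^2)$, and let $I$ be the fundamental
ideal of the Witt ring of $K$. If $A$ has degree $n=2^r$, then
$\frac n2[A]$ has index at most $2$. Let $q'_A$ be the norm form of the
quaternion algebra in this class.

\begin{lemma}\label{trace}
Let $n=2^r\geq4$. Then $q_A-q'_A\in I^4$, and its class $e(A)$ in
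$H^4(K,\Z/2)\subset H^4(K)$ is a normalised invariant. This invariant
vanishes on symbol algebras of degree $n$, and it is ramified.
\end{lemma}

\begin{proof}
Both $-1$ and $n$ are squares in $k$. For even $d$, the standard basis of
$(s,t)_d$ shows that its trace form is Witt equivalent to
$\langle d\rangle\langle1,s,t,st\rangle$. So $q_A=q'_A$ in the Witt ring
when $A$ is a symbol algebra of degree $n$, and in particular when $A$
is split.

In general $q_A$ has trivial discriminant and Clifford invariant
$\frac n2[A]$ \cite{LeM}, so $q_A-q'_A\in I^3$. Its Arason invariant lies
in $\Inv^3(n)$ and is therefore decomposable. It vanishes on symbol
algebras, so it is zero by lemma \ref{test}. Hence $q_A-q'_A\in I^4$.

Finally, take $A=(s_1,t_1)_{n/2}\otimes(s_2,t_2)_2$ with independent
variables $s_1,t_1,s_2,t_2$. Then $q'_A$ is hyperbolic and
$e(A)=(s_1)\cup(t_1)\cup(s_2)\cup(t_2)$, which has non-zero residues.
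\end{proof}

We now drop the assumption that $n$ is a prime power. When $4$ divides
$n$ we define $e(A)$ to be the value of $e$ on the $2$-primary factor of
$A$.

\begin{theorem}\label{class}
Let $k$ be a field of characteristic $0$ containing a primitive $n$th
root of unity. If $4$ divides $n$, every normalised invariant of degree
four of central simple algebras of degree $n$ is uniquely of the form
\[
A\longmapsto x\cup[A]+\epsilon\,e(A),\qquad x\in K_2(k)/n,\quad
\epsilon\in\Z/2 .
\]
If $4$ does not divide $n$, it is uniquely of the form
$A\mapsto x\cup[A]$. In both cases every non-zero normalised invariant
is ramified.
\end{theorem}

\begin{proof}
By lemma \ref{primary} we may assume that $n$ is a prime power. If
$x\neq0$, the displayed invariant has a non-zero residue at $(s,t)_n$,
by lemmas \ref{test} and \ref{trace}. If $x=0$ and $\epsilon\neq0$, it is
ramified by lemma \ref{trace}. This proves uniqueness and ramification
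for the invariants listed. By theorems \ref{bound} and \ref{torsion}
there are no others.
\end{proof}

\begin{theorem}\label{unram}
Let $k$ be as in theorem \ref{class}, let $g\geq2$, and let $K$ be the
field of rational invariants of $g$ matrices of size $n$ under
simultaneous conjugation. Then $H^4_{nr}(K/k)=H^4(k)$.
\end{theorem}

\begin{proof}
The action of $G$ on $M_n^g$ is generically free, so by the no-name lemma
$K$ is stably isomorphic to $k(Y)$. A class in $H^4_{nr}(k(Y)/k)$ lies
in $H^0(Y,\cH^4)$, and so it is the generic value of an invariant. After
subtracting a constant the invariant is normalised. It is not ramified,
by lemma \ref{test}, so it is zero by theorem \ref{class}.
\end{proof}

\begin{theorem}\label{quiver}
Let $k$ be algebraically closed of characteristic $0$. Let $\alpha$ be a
Schur root of a quiver and let $\mathcal{M}$ be a moduli space of stable
representations of dimension vector $\alpha$. Then for every field $L$
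containing $k$,
\[
H^4_{nr}(L(\mathcal{M})/L)=H^4(L).
\]
Consequently, for every smooth projective variety $Z$ birational to
$\mathcal{M}$, the map $\CH^3(Z_L)\to H^6_{\et}(Z_L,\Z(3))$ is injective.
\end{theorem}

\begin{proof}
Let $n=\hcf_v(\alpha(v))$ and $g=1-\langle\alpha/n,\alpha/n\rangle$. By
\cite[Theorem 6.3]{Sch}, $\mathcal{M}$ is birational to the variety of
$g$ matrices of size $n$ up to simultaneous conjugacy. If $n=1$ this is
rational. If $n>1$ then $g\geq2$, because real and isotropic Schur roots
are indivisible, and theorem \ref{unram} applies over $L$. Finally,
$H^0(Z_L,\cH^4)$ is the group just computed, and constant classes come
from $H^5_{\et}(Z_L,\Z(3))$. So the last statement follows from
(\ref{BLseq}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} B. Antieau and B. Williams, The topological period-index
problem over 6-complexes, J. Topol. 7 (2014).

\bibitem{BM} S. Baek and A. Merkurjev, Invariants of simple algebras,
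Manuscripta Math. 129 (2009).

\bibitem{Bel} P. Belmans, The generic division algebra of degree 5 has
rational center, arXiv:2612.01836.

\bibitem{BPT} P. Belmans, G. Petrella and S. Torres, Brauer groups of
resolved quiver moduli via gerbes, arXiv:2607.06164.

\bibitem{BL} C. Bessenrodt and L. Le Bruyn, Stable rationality of
certain $PGL_n$-quotients, Invent. Math. 104 (1991).

\bibitem{GMS} S. Garibaldi, A. Merkurjev and J.-P. Serre,
\emph{Cohomological invariants in Galois cohomology}, University
Lecture Series 28, Amer. Math. Soc., 2003.

\bibitem{Gu1} X. Gu, On the cohomology of the classifying spaces of
projective unitary groups, J. Topol. Anal. 13 (2021).

\bibitem{Gu2} X. Gu, A distinguished subring of the Chow ring and
cohomology of $BPGL_n$, arXiv:2012.00199.

\bibitem{Kahn} B. Kahn, Classes de cycles motiviques \'etales, Algebra
Number Theory 6 (2012).

\bibitem{KM} N. Karpenko and A. Merkurjev, Chow filtration on
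representation rings of algebraic groups, Int. Math. Res. Not. (2021).

\bibitem{LS} L. Le Bruyn and A. Schofield, Rational invariants of quivers
and the ring of matrixinvariants, in \emph{Perspectives in ring
theory}, Kluwer, 1988.

\bibitem{LM} M. Levine and F. Morel, \emph{Algebraic cobordism},
Springer, 2007.

\bibitem{LeM} D. Lewis and J. Morales, The Hasse invariant of the trace
form of a central simple algebra, Publ. Math. Fac. Sci. Besan\c{c}on
(1994).

\bibitem{Mer} A. Merkurjev, Degree three cohomological invariants of
semisimple groups, J. Eur. Math. Soc. 18 (2016).

\bibitem{RST} M. Rost, J.-P. Serre and J.-P. Tignol, La forme trace d'une
alg\`ebre simple centrale de degr\'e 4, C. R. Math. Acad. Sci. Paris 342
(2006), 83--87.

\bibitem{Sal85} D. Saltman, The Brauer group and the center of generic
matrices, J. Algebra 97 (1985).

\bibitem{Sal97} D. Saltman, $H^3$ and generic matrices, J. Algebra 195
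(1997).

\bibitem{Sch} A. Schofield, Birational classification of moduli spaces of
representations of quivers, Indag. Math. 12 (2001).

\bibitem{Sil} J. Silverman, \emph{The arithmetic of elliptic curves},
Springer, 1986.

\bibitem{Tot} B. Totaro, The Chow ring of a classifying space, in
\emph{Algebraic $K$-theory}, Proc. Sympos. Pure Math. 67, 1999.

\bibitem{Voe} V. Voevodsky, On motivic cohomology with
$\Z/l$-coefficients, Ann. of Math. 174 (2011).

\bibitem{Voi} C. Voisin, Degree 4 unramified cohomology with finite
coefficients and torsion codimension 3 cycles, in \emph{Geometry and
arithmetic}, Eur. Math. Soc., 2012.

\end{thebibliography}

\end{document}
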